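# The fundamental lemma for twisted endoscopy: Iwahori level and arbitrary characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the fundamental lemma for twisted endoscopy, for all spherical functions, over every non-archimedean local field. The characteristic is arbitrary and may divide the order of the twist. Over the same fields, we prove that every Iwahori-biinvariant function has an Iwahori-biinvariant transfer compatible with the action of the Bernstein centre. The argument is spectral in characteristic zero and uses close fields in positive characteristic.

**Contents.** 1. Introduction. 2. Statement of the theorems. 3. The case where $F$ has characteristic zero. 4. The case where $F$ has positive characteristic.

## 1. Introduction

**1.1.** — Over a $p$-adic field the twisted fundamental lemma is known for all spherical functions. Lemaire, Mœglin and Waldspurger [LMW] reduced it to the unit elements, and Lemaire and Waldspurger [LW] then removed the restriction on $p$.

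In characteristic $p$, the lemma for ordinary endoscopy is due to Casselman, Cely and Hales [CCH] for large $p$, to Wang [Wa] for $p$ greater than twice the Coxeter number, and to Bartling and Ito [BI] for all $p$. The paper [BI] also treats base change, and mentions general twisted endoscopy as a possible extension. The existence of transfer in characteristic $p$ was proved by Gordon and Hales [GH] for ordinary endoscopy and large $p$.

**1.2.** — Haines has conjectured that twisted transfer commutes with the stable Bernstein centre [H2, §6]. For base change, this is known on the centres of parahoric Hecke algebras [H1], [BI], and for some other principal series blocks [Li], [J]. Kazhdan and Varshavsky [KV] computed the transfer of Deligne–Lusztig functions for large $p$. Stability of the centre, which is the case $G'=G$, is the subject of recent work of Hansen [Han]. We use none of these results.

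**1.3.** — Let $F$ be any non-archimedean local field. Let $(\tilde G,\omega)$ be an unramified twisted space with character, and $\mathbf G'$ an unramified endoscopic datum for it. Let $\tilde K,\tilde K'$ be the hyperspecial subspaces and $I,I'$ the Iwahori subgroups. The Satake isomorphisms give a homomorphism $b$ between the spherical Hecke algebras, or equivalently between the centres of the Iwahori–Hecke algebras. We prove the following (2.6).

1. For every spherical function $f$, the function $b(f)*\mathbf 1_{\tilde K'}$ is a transfer of $f*\mathbf 1_{\tilde K}$.
2. For every $I$-biinvariant function $f$ on $\tilde G(F)$, there is an $I'$-biinvariant function $f'$ on $\tilde G'(F)$ such that $b(z)*f'$ is a transfer of $z*f$ for all central $z$.

The first statement extends the theorem of [LMW] and [LW] to all characteristics. The second is Haines' conjecture at Iwahori level for unramified data. To our knowledge it is new even for ordinary endoscopy over $\mathbb Q_p$. In characteristic $p$, the existence of a transfer of $f$ is part of the assertion.

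We do not prove the existence of transfer for arbitrary smooth functions in characteristic $p$, nor Haines' conjecture for the other Bernstein components.

**1.4.** — Here is the argument in characteristic zero. The main point (3.4) is that if a stable virtual character of $\tilde G'(F)$ has no Iwahori-spherical constituent above a given Satake parameter, then its transfer has none with that parameter. Induction on Levi subgroups reduces this to virtual characters whose proper Jacquet modules vanish. Aubert duality places these in the unitary unramified principal series, where [LMW] applies. This use of duality and temperedness is borrowed from the theory of weights of Hecke algebra modules [EM], [BC]; see also [AO], [Ma]. The elliptic inner product and the trace Paley–Wiener theorem then give the second statement.

**1.5.** — We pass to characteristic $p$ by close fields [De], [K], as suggested in [LMW, 1.3] and carried out in other cases in [BI]. Our ring $R$ (4.1) is an ultraproduct version of a henselian ring introduced by Li-Huerta [LH].

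When $p$ divides the order of the twist, centralizers may fail to be smooth, and a stable class may contain infinitely many rational classes. We therefore integrate over the whole stable class against its Gelfand–Leray measure, as Frenkel, Langlands and Ngô do in the untwisted case [FLN]. This also turns the comparison between close fields into a comparison of volumes.

## 2. Statement of the theorems

### 2.1. The objects; hypotheses and conventions

Let $\mathfrak o$ be the ring of integers of $F$, $\varpi$ a uniformizer, and $k$ the residue field, of cardinality $q$ and characteristic $p$. Let $F^s$ be a separable closure, $\Gamma_F$ and $W_F$ the Galois and Weil groups, $I_F$ the inertia group and $\phi$ a Frobenius element.

**Hypotheses.**

- $G$ is a reductive group over $\mathfrak o$ with a pinning $(B,T,\{E_\alpha\})$ defined over $\mathfrak o$, and $\theta$ is an $\mathfrak o$-automorphism of finite order preserving the pinning.
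- $\tilde G=G\delta_0$ is a twisted space over $\mathfrak o$ with $\mathrm{Int}_{\delta_0}=\mathrm{Int}_{t_0}\circ\theta$. Here $t_0\in T(\mathfrak o^{\rm nr})$, and $\zeta(\sigma)=\sigma(t_0)t_0^{-1}$ is central for all $\sigma\in\Gamma_F$.
- $\omega$ is an unramified character of $G(F)$, given by an element $a(\phi)\in Z(\hat G)$.

These are the unramified spaces of [LMW, 2.1, 2.6]. Put $e=t_0^{-1}\delta_0$, so that $\mathrm{Int}_e=\theta$. Put $K=G(\mathfrak o)$ and $\tilde K=K\delta_0$. Let $I\subset K$ be the Iwahori subgroup attached to $B$, and $W$ the absolute Weyl group.

### 2.2. Unramified endoscopic data

An unramified datum $\mathbf G'$ is given by $\tilde s=s\hat\theta$, with $s\in\hat T$, and by $\mathbf h=(h,\phi)\in{}^LG$, such that $\tilde s\mathbf h=a(\phi)\mathbf h\tilde s$. We require $\mathbf h$ to preserve a pinning of $\hat G'=\hat G_{\tilde s}$ with Borel pair $(\hat B\cap\hat G',\hat T^{\hat\theta,\circ})$. This defines a pinned group $(G',B',T')$ over $\mathfrak o$, with Weyl group $W'\subset W^\theta$, and $\mathbf h$ embeds ${}^LG'$ in ${}^LG$. The datum need not be elliptic.

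Over $\mathfrak o^{\rm nr}$ there is a surjection $\xi:T\to T'$ with kernel $(1-\theta)T$. It is Galois equivariant up to $W^\theta$. The endoscopic space is $\tilde G'=G'e'$, where $e'$ centralizes $G'$ and $\sigma(e')=\xi(\zeta(\sigma))^{-1}e'$. Put $\tilde T'=T'e'$. By Lang's theorem we can choose $\delta_0'\in\tilde T'(\mathfrak o)$. Define $K'$, $\tilde K'=K'\delta_0'$ and $I'$ as above.

In characteristic zero such a datum is relevant [MW, I.6.2]. This forces $\omega$ to be trivial on $Z(G;F)^\theta$, as [LMW] requires.

**Lemma.** *If $F$ has characteristic $p$, all these objects come by base change from objects of the same kind over the Witt ring $\mathbb W=W(k)$.*

*Proof.* Only $t_0$ needs attention. Write $t_0=\bar t_0t_1$ with $\bar t_0\in T(\bar k)$ and $t_1\equiv1$ modulo $\varpi$. The cocycle $\sigma(t_1)t_1^{-1}$ is central. Principal units are torsion free, so it takes values in the principal units of the maximal central torus, and is a coboundary there. Hence $t_1$ is the product of a central element and an element of $T(\mathfrak o)$. Absorbing these into $e$ and $\delta_0$, we may assume $t_0=\bar t_0$. Now take the Teichmüller lift. ∎

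### 2.3. Regular elements

For a root $\alpha$, let $N\alpha$ be the sum of its $\theta$-orbit. Restrict the roots to the maximal subtorus of $T^\theta$. We say that $\alpha$ has type 2 if twice its restriction is a restricted root, type 3 if half its restriction is, and type 1 otherwise. For $\nu\in T$ put
$$D(\nu e)=\det(1-\mathrm{Ad}(\nu e)\mid\mathfrak g/\mathfrak t).$$
This is the product, over $\theta$-orbits of roots, of $1-N\alpha(\nu)$ in types 1 and 2, and of $1+N\alpha(\nu)$ in type 3. It is a $W^\theta$-invariant function of $\xi(\nu)e'$. Let $D'$ be the discriminant of $\tilde G'$.

Let $\tilde T'_{\rm reg}$ be the open subscheme of $\tilde T'$ on which $D$ is invertible and $W^\theta$ acts freely. On it $D'$ is invertible too. Put $\mathfrak c=\tilde T'_{\rm reg}/W^\theta$. The following lemma holds over $\mathfrak o$, and over $\mathbb W$ in the situation of the lemma of 2.2.

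**Lemma.** *The conjugates of the elements $\nu e$ with $\xi(\nu)e'\in\tilde T'_{\rm reg}$ form an open subscheme $\tilde G_{\rm reg}$ of $\tilde G$. The rule $g^{-1}\nu eg\mapsto\xi(\nu)e'$ defines a smooth morphism $c:\tilde G_{\rm reg}\to\mathfrak c$, whose graph is closed in $\tilde G\times\mathfrak c$.*

*Proof.* We may work over the maximal unramified extension of the base. Let $\tilde T_{\rm reg}\subset Te$ be the inverse image of $\tilde T'_{\rm reg}$. Let $Y$ be the quotient of $G\times\tilde T_{\rm reg}$ by the action $t\cdot(g,y)=(tg,tyt^{-1})$ of $T$. Since $D$ is invertible, the map $\mu:Y\to\tilde G$, $(g,y)\mapsto g^{-1}yg$, is étale. Its image is $\tilde G_{\rm reg}$.

The group $W^\theta$ acts on $Y$ through its Tits lifts, which are fixed by $\theta$. The action is free because $Y\to\tilde T'_{\rm reg}$ is equivariant.

It is also transitive on the geometric fibres of $\mu$. These fibres are finite, so the reduced connected centralizer of $y\in\tilde T_{\rm reg}$ is the maximal subtorus of $T^\theta$, whose centralizer is $T$. An element conjugating $y$ into $\tilde T_{\rm reg}$ therefore normalizes $T$, and its class in $W$ commutes with $\theta$. Thus $Y$ is a $W^\theta$-torsor over $\tilde G_{\rm reg}$, and the smooth map $Y\to\tilde T'_{\rm reg}$ descends to $c$.

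Let $U$ be the unipotent radical of $B$. Filtering $U$ by height shows that $(u,y)\mapsto u^{-1}yu$ is an isomorphism $U\times\tilde T_{\rm reg}\to U\tilde T_{\rm reg}$. So $Y$ classifies pairs consisting of a Borel subgroup and an element of $\tilde G$ which normalizes it and has regular image in $\tilde T'$. The flag variety is proper, hence so is $Y\to\tilde G\times\tilde T'_{\rm reg}$. The graph of $c$ is the image of $Y$ in $\tilde G\times\mathfrak c$, and is therefore closed. ∎

The same proof gives an open subscheme $\tilde G'_{\rm reg}$ of $\tilde G'$, with a smooth map to $\tilde T'_{\rm reg}/W'$ whose graph is closed. Composing with the projection to $\mathfrak c$ gives a map that we again call $c$. The points of $\tilde G_{\rm reg}$ and $\tilde G'_{\rm reg}$ are the strongly regular and the strongly $\tilde G$-regular elements.

Put $\mathcal D=\tilde G'_{\rm reg}\times_{\mathfrak c}\tilde G_{\rm reg}$. A *diagram* for $(\delta,\gamma)\in\mathcal D$ is a triple $(g',g,\nu)\in G'\times G_{\rm SC}\times T$ such that
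$$\gamma=g^{-1}\nu e\,g,\qquad \delta=g'^{-1}\xi(\nu)e'g'.$$
By the proof above, the scheme of diagrams is a torsor under a torus over an étale cover of $\mathcal D$. In particular it is smooth and surjective over $\mathcal D$.

### 2.4. The transfer factor

We use the normalized factor of [MW, I.6.3], recalled in [LMW, 5.4]. It is built on the twisted splitting invariant of [KS2], which makes sense in every characteristic.

Let $(\delta,\gamma)\in\mathcal D(F)$, and choose a diagram over $F^s$. Let $w_\sigma\in W^\theta$ and $w'_\sigma\in W'$ be the classes of $g\sigma(g)^{-1}$ and $g'\sigma(g')^{-1}$. Let $S$ be the torus $T$ with the Galois action $\sigma_S=w_\sigma\circ\sigma$. Choose $a$-data $(a_\alpha)$ and $\chi$-data $(\chi_\alpha)$ for the restricted roots of $S$, taking the same data for a restricted root and for its double.

Put $\Delta_{II}=\prod\chi_\alpha(d_\alpha)$. The product runs over the Galois orbits of restricted roots of types 1 and 2, and
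$$d_\alpha=\begin{cases}(N\alpha(\nu)-1)/a_\alpha&\text{in type 1, if }N\hat\alpha(s)\neq1,\\ (N\alpha(\nu)^2-1)/a_\alpha&\text{in type 2, if }N\hat\alpha(s)\neq\pm1,\\ N\alpha(\nu)+1&\text{in type 2, if }N\hat\alpha(s)=-1,\\ 1&\text{otherwise.}\end{cases}$$

Write $h$ as the product of $z_h\in Z(\hat G)$ and the image of some $h_{\rm sc}\in\hat G_{\rm SC}$. Let $\tilde\lambda$ be the function on $\tilde G(F)$ equal to $\mu(z_h)$ on $K\mu(\varpi)\tilde K$, for $\mu\in X_*(T)^\phi$. For $u\in W_F$ with image $\sigma\in\Gamma_F$, put
$$V(\sigma)=\Big(\prod_{\alpha>0,\ \sigma_S^{-1}\alpha<0}\check\alpha(a_\alpha)\Big)\,n(w_\sigma)\,\sigma(g)g^{-1},$$
$$t(u)=\hat r(u)\,\hat n(w_\sigma)\,h_{\rm sc}(u)^{-1}\,\hat n'(w'_\sigma)^{-1}\,\hat r'(u)^{-1}.$$
Here $n,\hat n,\hat n'$ are the Tits sections, and $h_{\rm sc}(u)$ is the unramified cocycle with value $h_{\rm sc}$ at $\phi$. The terms $\hat r,\hat r'$ are the cochains attached to the $\chi$-data in [LS, 2.5]. Their definition involves only the group $W_F$, its action on the roots, and the $\chi_\alpha$ viewed as characters of subgroups of $W_F$.

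The pairs $(V,\nu_{\rm ad})$ and $(t,s_{\rm ad})$ are hypercocycles for $1-\theta:S_{\rm sc}\to S_{\rm ad}$ and for the dual complex. The transfer factor is
$$\Delta(\delta,\gamma)=\Delta_{II}\;\tilde\lambda(\gamma)\;\langle(V,\nu_{\rm ad}),(t,s_{\rm ad})\rangle^{-1}.\tag{1}$$

We express the pairing as follows. Take a finite Galois extension $L/F$ over which all the objects are defined and $S$ is split. Put
$$J=\mathrm{Res}_{L/F}S_{\rm sc},\qquad S_1=(J\times S_{\rm ad})/S_{\rm sc},$$
where $S_{\rm sc}$ is embedded by $x\mapsto(x,(1-\theta)(x)^{-1})$. The module $J(L)$ is induced, so $V(\sigma)=\sigma(j)j^{-1}$ for some $j\in J(L)$. Then $\nu_1=(j^{-1},\nu_{\rm ad})$ lies in $S_1(F)$. Choose $\hat\jmath\in\hat J$ above $s_{\rm ad}$. Then $t_1(u)=(u(\hat\jmath)\hat\jmath^{-1},t(u))$ is a cocycle with values in $\hat S_1$, and
$$\langle(V,\nu_{\rm ad}),(t,s_{\rm ad})\rangle=\langle\nu_1,t_1\rangle,\tag{2}$$
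where the right side is the Langlands pairing for the torus $S_1$.

In characteristic zero, (2) follows from the functoriality of the pairing and from [KS1, (A.3.13)], read as in [KS2, 4.3]. In characteristic $p$ we take (1) and (2) as the definition. We show in 4.3 and 4.4 that $\Delta$ is then independent of the choices and locally constant, that it depends only on the stable class of $\delta$, and that
$$\Delta(\delta,g^{-1}\gamma g)=\omega(g)\Delta(\delta,\gamma),\qquad g\in G(F).\tag{3}$$

### 2.5. Transfer

Give volume 1 to $K,K',\tilde K,\tilde K'$. Let $\delta\in\tilde G'_{\rm reg}(F)$. Let $S'$ be its centralizer, and fix a Haar measure on $S'(F)$. The map $c$ is étale on the regular part of $S'\delta$, so we get a measure on $\mathfrak c(F)$ near $c(\delta)$. Dividing the measure of $\tilde G(F)$ by this one gives a measure $d\mu_\delta$ on the fibre of $c$ above $c(\delta)$. For $f\in C_c^\infty(\tilde G(F))$ put
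$$O^{\mathbf G'}(\delta,f)=|D(\delta)|^{-1/2}\int_{c(\gamma)=c(\delta)}\Delta(\delta,\gamma)f(\gamma)\,d\mu_\delta(\gamma).\tag{1}$$
The integrand has compact support, by the lemma of 2.3.

Define $SO(\delta,f')$ in the same way on $\tilde G'$, using $D'$, the map to $\tilde T'_{\rm reg}/W'$, and $\Delta=1$. We call $f'$ a *transfer* of $f$ if $SO(\delta,f')=O^{\mathbf G'}(\delta,f)$ for all $\delta\in\tilde G'_{\rm reg}(F)$.

**Lemma.** *$SO$ is the usual normalized stable orbital integral. In characteristic zero, (1) is the endoscopic orbital integral of [LMW, 2.7].*

*Proof.* Suppose $T^\theta$ is smooth over $F$. Then the $G(F)$-orbits in the fibre are open. Give $G^\gamma(F)$ the measure $dg^\gamma$ deduced from that of $S'(F)$ by the exact sequence
$$0\to\mathrm{Lie}\,G^\gamma\to\mathrm{Lie}\,S\xrightarrow{1-\theta}\mathrm{Lie}\,S\to\mathrm{Lie}\,S'\to0.$$
The differential of the orbit map is $\mathrm{Ad}(\gamma)-1$, so $d\mu_\delta=|D(\delta)|\,dg/dg^\gamma$ on the orbit of $\gamma$. By 2.4(3),
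$$O^{\mathbf G'}(\delta,f)=|D(\delta)|^{1/2}\sum_\gamma\Delta(\delta,\gamma)\int_{G^\gamma(F)\backslash G(F)}\omega(g)f(g^{-1}\gamma g)\,\frac{dg}{dg^\gamma}.$$
The case $\theta=1$ gives the first assertion.

In characteristic zero, put $d_\theta=|\det(1-\theta\mid\mathfrak t/\mathfrak t^\theta)|$. The measure used in [LMW] is $d_\theta\,dg^\gamma$, and the discriminant used there is $d_\theta|D|$. Passing from $G^\gamma$ to its identity component produces the index $[G^\gamma(F):G_\gamma(F)]$. This gives the formula of [LMW]. ∎

**Remark.** Formula (1) is needed when $T^\theta$ is not smooth, for instance for the outer twist of $GL_{2n+1}$ in characteristic 2. Already for $n=0$, the stable class is $F^\times\theta$ and the rational classes are indexed by the infinite group $F^\times/F^{\times2}$.

We shall use an integrated form of the definition. For a compact open subset $\Omega$ of the regular part of $S'(F)\delta$, put
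$$\Theta_\Omega(\gamma)=|D(\gamma)|^{-1/2}\sum_{\delta_1\in\Omega,\ c(\delta_1)=c(\gamma)}\Delta(\delta_1,\gamma),$$
$$\Theta'_\Omega(\delta_2)=|D'(\delta_2)|^{-1/2}\,\#\{\delta_1\in\Omega\text{ stably conjugate to }\delta_2\}.$$
Extend both functions by zero outside the regular sets. By Fubini's theorem, $\int f\Theta_\Omega=\int_\Omega O^{\mathbf G'}(\delta_1,f)\,d\delta_1$, and similarly on $\tilde G'$. Both orbital integrals are locally constant in $\delta_1$, since they are fibre integrals along a submersion. Hence $f'$ is a transfer of $f$ if and only if
$$\int_{\tilde G(F)}f\,\Theta_\Omega=\int_{\tilde G'(F)}f'\,\Theta'_\Omega\tag{2}$$
for all $\Omega$. It is enough to check (2) on a basis of neighbourhoods of each $\delta$.

### 2.6. The fundamental lemma

Let $\mathcal H$ and $\tilde{\mathcal H}$ be the spaces of compactly supported $I$-biinvariant functions on $G(F)$ and on $\tilde G(F)$. Let $\mathcal Z$ be the centre of $\mathcal H$. The map $z\mapsto z*\mathbf 1_K$ identifies $\mathcal Z$ with the spherical Hecke algebra $\mathcal H_K$. Both are the algebra of regular functions on the variety $\mathcal X$ of Satake parameters.

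Use primes for $G'$. The embedding ${}^LG'\to{}^LG$ gives a map $\mathcal X'\to\mathcal X$ with finite fibres. Dually it gives homomorphisms $b:\mathcal Z\to\mathcal Z'$ and $b:\mathcal H_K\to\mathcal H_{K'}$.

**Theorem 1.** *Let $F$ be any non-archimedean local field. For every $f\in\mathcal H_K$, the function $b(f)*\mathbf 1_{\tilde K'}$ is a transfer of $f*\mathbf 1_{\tilde K}$.*

**Theorem 2.** *Let $F$ be any non-archimedean local field. For every $f\in\tilde{\mathcal H}$ there exists $f'\in\tilde{\mathcal H}'$ such that $b(z)*f'$ is a transfer of $z*f$ for all $z\in\mathcal Z$. If $F$ has characteristic zero, every transfer of $f$ that lies in $\tilde{\mathcal H}'$ has this property.*

In characteristic zero, Theorem 1 is the result of [LMW] and [LW], and we shall use it.

**Remark.** Let $\mathcal P\supset I$ be a parahoric subgroup normalized by $\delta_0$. For $f=\mathbf 1_{\mathcal P\delta_0}$, Theorem 2 is a fundamental lemma for the centre of the Hecke algebra of $\mathcal P$. We do not give a formula for $f'$ in general.

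## 3. The case where $F$ has characteristic zero

### 3.1. Spectral transfer

Multiplying $h$ by an element of $Z(\hat G)$ or $Z(\hat G')$ multiplies $\Delta$ by an unramified character of $\tilde G(F)$ or $\tilde G'(F)$, and translates $b$ accordingly. This does not affect Theorem 2.

We use this freedom as follows. For $N$ sufficiently divisible, $\mathbf h^N=(h_N,\phi^N)$, where $h_N\in\hat T$ centralizes $\hat G'$ and is fixed by $\hat\theta$ modulo $Z(\hat G)$. Averaging over $\hat\theta$ shows that the positive part of $h_N$ lies in $Z(\hat G')Z(\hat G)$. We may therefore assume that $h_N$ lies in the maximal compact subgroup of $\hat T$. Then $\omega$ is unitary, and tempered parameters map to tempered parameters.

Let $\mathbf D(\tilde G)$ be the span of the tempered characters of $(\tilde G(F),\omega)$, and $\mathbf D_{\rm ell}(\tilde G)$ its elliptic part. The latter carries an inner product. It has an orthogonal basis $(\Theta_\tau)$, and the constituents of a given $\Theta_\tau$ lie in a single representation induced from a discrete series [LMW, 4.3].

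Let $\mathbf D_{\mathbb C}$ be the span of all characters of finite length, and $\mathbf D_{{\rm ell},\mathbb C}$ the span of the unramified twists of $\mathbf D_{\rm ell}$. For a space with inner torsion and trivial character, the prefix $\mathbf S$ denotes the stable subspace. We write $i$ and $r$ for normalized induction and Jacquet functors. We use the following known results.

**(a)** ([A], [W, 2.12], [MW, XI]; see [LMW, 3.4].) We have
$$\mathbf D(\tilde G')=\bigoplus_{M'}i_{M'}\big(\mathbf D_{\rm ell}(\tilde M')^{W(M')}\big),$$
the sum being over classes of Levi subgroups, and $i_{M'}$ is injective on these invariants. The same holds for $\mathbf{SD}$. An element of $\mathbf D_{\rm ell}$ is determined by its values on the elliptic set, and is stable if it is stable there. A function annihilated by $\mathbf{SD}(\tilde G')$ has zero stable orbital integrals.

**(b)** (Trace Paley–Wiener theorem, [W, §6].) Let $\ell_{M'}$ be $W(M')$-invariant linear forms on the spaces $\mathbf D_{\rm ell}(\tilde M')$. Suppose they are supported on finitely many families of unramified twists, and are regular along these families. Then there is a function $f'$ with $\ell_{M'}(\Theta)=i_{M'}(\Theta)(f')$ for all $M'$ and $\Theta$.

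**(c)** ([MW, I and XI]; see [LMW, 2.10, 3.3, 3.4].) Every smooth compactly supported function has a transfer. Dually there is a map $\mathbf T:\mathbf{SD}(\tilde G')\to\mathbf D(\tilde G)$. If $\mathbf G'$ is elliptic, $\mathbf T$ preserves the elliptic parts. Each Levi subgroup $M'$ of $G'$ underlies an elliptic unramified datum $\mathbf M'$ for a Levi subspace $\tilde M$, and $\mathbf T\circ i_{M'}=i_{\tilde M}\circ\mathbf T_{\mathbf M'}$.

**(d)** ([LMW, 4.4, 4.6].) Suppose $\tilde G$ has inner torsion and $\omega=1$. Then $\mathbf D_{\rm ell}(\tilde G)$ is the orthogonal sum of $\mathbf{SD}_{\rm ell}(\tilde G)$ and of the images of the elliptic transfers $\mathbf T_{\mathbf G''}$ from the proper elliptic data. Each $\mathbf T_{\mathbf G''}$ is a positive multiple of a partial isometry. Its image transforms under $G_{\rm AD}(F)$ by a character, and this character is ramified if $\mathbf G''$ is.

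**(e)** ([LMW, 4.8, 4.11, 4.12], completed by [LW].) Suppose $\mathbf G'$ is elliptic. Let $\mathrm{pr}_{\rm nr}$ be the projection onto the constituents of unitary unramified principal series. Then $\mathrm{pr}_{\rm nr}\mathbf T$ vanishes on $\mathbf{SD}_{\rm ell}(\tilde G')$ unless $G'$ is a torus. If $G'$ is a torus, it vanishes on the ramified characters. In that case the transfer of an unramified unitary character has only Iwahori-spherical constituents, and their Satake parameter is the image of that of the character.

The decompositions in (a) remain true with subscripts $\mathbb C$. Indeed, the sum spans by the Langlands classification. Take $M'$ maximal among the Levi subgroups with a non-zero component, evaluate at the elliptic elements of $\tilde M'$, and separate central characters. This shows that the sum is direct, and by descending induction that the components of a stable element are stable. Consequently $\mathbf T$ maps $\mathbf{SD}_{\mathbb C}(\tilde G')$ to $\mathbf D_{\mathbb C}(\tilde G)$, and (c) still holds.

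For $x\in\mathcal X$, let $\mathrm{pr}_x$ be the projection of $\mathbf D_{\mathbb C}(\tilde G)$ onto the Iwahori-spherical constituents with Satake parameter $x$. On a Levi subspace or an endoscopic space, $\mathrm{pr}_x$ denotes the sum of the projections attached to the parameters above $x$. Put $\mathrm{pr}_I=\sum_x\mathrm{pr}_x$.

These projections commute with $i$ and $r$. On $\mathbf D_{\rm ell}$, the $\mathrm{pr}_x$ are mutually orthogonal projections of finite rank. For $f\in\tilde{\mathcal H}$ and $z\in\mathcal Z$,
$$\Theta(z*f)=\sum_x z(x)\,(\mathrm{pr}_x\Theta)(f).\tag{1}$$

### 3.2. Jacquet modules

The next lemma is due to Hiraga [Hi] for ordinary endoscopy and to Xu [X1, Appendix C] for twisted endoscopy. We give the proof in our setting.

**Lemma.** *Let $\tilde P=\tilde MU$ be a standard parabolic subspace. There are finitely many standard parabolic subgroups $P'_j=M'_jU'_j$ of $G'$, unramified data $\mathbf M'_j$ for $\tilde M$ with underlying groups $M'_j$, and constants $c_j$, with the following properties. The embeddings of ${}^LM'_j$ in ${}^LG$ through ${}^LM$ and through ${}^LG'$ are conjugate. For $\Theta'\in\mathbf{SD}_{\mathbb C}(\tilde G')$, each $r_{P'_j}\Theta'$ is stable, and*
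$$r_{\tilde P}\mathbf T\Theta'=\sum_jc_j\,\mathbf T_{\mathbf M'_j}(r_{P'_j}\Theta').$$

*Proof.* Underline a character to indicate multiplication by the square root of the absolute value of the discriminant. Choose a dominant $\lambda\in X_*(T)^{\theta,\phi}$ with centralizer $M$, and put $a=\lambda(\varpi)$. For strongly regular $\gamma\in\tilde M(F)$, the twisted Casselman formula ([R], [X1, Appendix C]) gives
$$\underline\Theta(a^m\gamma)=\underline{r_{\tilde P}\Theta}(a^m\gamma)\qquad(m\gg0).$$
The values of a virtual character of $\tilde M(F)$ at $a^m\gamma$ form a linear combination of exponentials in $m$. So an identity between such values that holds for large $m$ also holds for $m=0$. Applied on $\tilde G'$, this shows that Jacquet functors preserve stability.

Let $\lambda'_j$ run over the elements of $W^\theta\xi(\lambda)$ that are dominant for $B'$ and fixed by the Frobenius of $G'$. Each defines a standard parabolic subgroup $P'_j$. Write $\lambda'_j=w\xi(\lambda)$, and conjugate $(\tilde s,\mathbf h)$ by a $\hat\theta$-fixed lift of $w^{-1}$. The new $\mathbf h$ fixes $\lambda$, so it lies in ${}^LM$. This gives the datum $\mathbf M'_j$.

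If $\delta$ corresponds to $\gamma\in\tilde M(F)$, a diagram carries $\lambda$ to a rational cocharacter of the centralizer of $\delta$. After conjugating $\delta$ in $G'(F)$, this cocharacter is one of the $\lambda'_j$. By strong regularity, $j$ depends only on the stable class of $\delta$. The stable classes in $\tilde G'$ that correspond to $\gamma$ are thus the disjoint union, over $j$, of the stable classes in $\tilde M'_j$ that correspond to $\gamma$ for $\mathbf M'_j$.

On the $j$-th part, $\Delta$ is a constant multiple $c_j$ of the factor for $\mathbf M'_j$ [MW, I.3.3], and $a^m\gamma$ corresponds to $\lambda'_j(\varpi)^m\delta$. Now evaluate the identity [LMW, 4.13(1)]
$$\underline{\mathbf T\Theta'}(\gamma)=\sum_\delta\Delta(\delta,\gamma)\,\underline{\Theta'}(\delta)$$
at $a^m\gamma$, and apply Casselman's formula on both sides. This gives the stated equality at $a^m\gamma$ for large $m$, hence at $\gamma$. ∎

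### 3.3. Virtual characters without Jacquet modules

**Lemma.** *Let $\Theta\in\mathbf D(\tilde G)$ satisfy $\mathrm{pr}_I\Theta=\Theta$, and $r_{\tilde P}\Theta=0$ for every proper parabolic subspace $\tilde P$. Then $\mathrm{pr}_{\rm nr}\Theta=\Theta$.*

*Proof.* Let $\pi$ be irreducible and Iwahori-spherical. Aubert's complex has terms $i_Pr_P\pi$, twisted by orientation signs, with $P$ standard. It is exact except at one end, where its cohomology is the irreducible dual $\hat\pi$. Moreover the exponents of $r_B\hat\pi$ are the transforms of those of $r_B\pi$ by the longest Weyl element $w_0$ [Au, Theorems 1.7 and 3.6, and the erratum].

The complex is built canonically from the coinvariants of $\pi$ under the unipotent radicals of all parabolic subgroups. So if $\pi$ extends to a representation $\tilde\pi$ of $(\tilde G(F),\omega)$, then $\tilde G(F)$ acts on the complex. The terms for which $P$ is not $\theta$-stable are permuted and contribute nothing to the trace. Hence, with signs independent of $\pi$,
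$$\sum_{\tilde P}\pm\,i_{\tilde P}r_{\tilde P}\Theta_{\tilde\pi}$$
is the character of an extension of $\hat\pi$ (compare [X2, Appendix A]).

By hypothesis, this operator sends $\Theta$ to $\pm\Theta$. By linear independence of twisted characters, the set of constituents of $\Theta$ is stable under $\pi\mapsto\hat\pi$. So for each constituent $\pi$, both $\pi$ and $\hat\pi$ are tempered.

By Casselman's criterion, the real parts of the exponents of $r_B\pi$ and of $r_B\hat\pi$ lie in the closed cone spanned by the positive roots. As $w_0$ sends this cone to its negative, these real parts vanish. Thus $\pi$ occurs in a unitary unramified principal series. ∎

### 3.4. Transfer and Satake parameters

**Proposition.** *Let $x\in\mathcal X$ and $\Theta'\in\mathbf{SD}_{\mathbb C}(\tilde G')$. If $\mathrm{pr}_x\Theta'=0$, then $\mathrm{pr}_x\mathbf T\Theta'=0$.*

*Proof.* We argue by induction on $\dim G$, for all unramified data at once. Write $\Theta'=\sum i_{M'}\Theta'_{M'}$ as in (a). The sum is direct, so $\mathrm{pr}_x\Theta'_{M'}=0$ for each $M'$. By (c) and the induction hypothesis, the terms for which $\tilde M\neq\tilde G$ contribute nothing to $\mathrm{pr}_x\mathbf T\Theta'$.

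We may therefore assume that $\mathbf G'$ is elliptic and that $\Theta'\in\mathbf{SD}_{{\rm ell},\mathbb C}(\tilde G')$. After separating central characters and twisting by a positive unramified character, we may assume $\Theta'\in\mathbf{SD}_{\rm ell}(\tilde G')$. Then $\Theta=\mathrm{pr}_x\mathbf T\Theta'$ is tempered.

Let $\tilde P$ be proper. By 3.2,
$$r_{\tilde P}\Theta=\sum_jc_j\,\mathrm{pr}_x\mathbf T_{\mathbf M'_j}(r_{P'_j}\Theta').$$
We have $\mathrm{pr}_x\,r_{P'_j}\Theta'=r_{P'_j}\mathrm{pr}_x\Theta'=0$. The induction hypothesis, applied to each parameter of $M$ above $x$, gives $r_{\tilde P}\Theta=0$.

By 3.3, $\Theta=\mathrm{pr}_x\mathrm{pr}_{\rm nr}\mathbf T\Theta'$. By (e), this is zero if $G'$ is not a torus. If $G'$ is a torus, (e) gives $\Theta=\mathbf T(\mathrm{pr}_x\Theta')=0$. ∎

### 3.5. The Iwahori part of a stable character

**Proposition.** *Suppose $\tilde G$ has inner torsion and $\omega=1$. Then $\mathrm{pr}_I\mathbf{SD}_{\rm ell}(\tilde G)$ is stable under every $\mathrm{pr}_x$.*

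*Proof.* Put $E_x=\mathrm{pr}_x\mathbf D_{\rm ell}(\tilde G)$. Let $\Pi$ be the orthogonal projection onto $\mathbf{SD}_{\rm ell}(\tilde G)$. We first show, by induction on $\dim G$, that
$$\Pi E_x\perp E_y\qquad\text{for }x\neq y.\tag{1}$$
Since $E_x\perp E_y$, it suffices by (d) to prove (1) with $\Pi$ replaced by $\mathbf T\mathbf T^*$. Here $\mathbf T$ is the elliptic transfer from a proper elliptic datum $\mathbf G''$, and $\mathbf T^*$ is its adjoint.

Suppose $\mathbf G''$ is ramified. The character in (d) is then non-trivial on $T_{\rm ad}(\mathfrak o)$. This group fixes $\delta_0$ and normalizes each double coset of $I$, so it fixes every function in $\tilde{\mathcal H}$. Hence the image of $\mathbf T$ annihilates $\tilde{\mathcal H}$, and is orthogonal to every $E_x$.

Suppose $\mathbf G''$ is unramified. Let $\Pi''$ be its stable projection, and put $E''_x=\mathrm{pr}_x\mathbf D_{\rm ell}(\tilde G'')$. A stable $\Theta''$ orthogonal to $\Pi''E''_x$ satisfies $\mathrm{pr}_x\Theta''=0$. By 3.4, $\mathbf T\Theta''$ is then orthogonal to $E_x$. Since $\Pi''E''_x$ has finite dimension, this means that $\mathbf T^*E_x\subset\Pi''E''_x$. By induction, $\Pi''E''_x\perp\Pi''E''_y$. Hence $\mathbf T^*E_x\perp\mathbf T^*E_y$, and (1) follows.

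By (1), the space $E^{\rm st}_x=\mathrm{pr}_I\Pi E_x$ is contained in $E_x$. If $v\in E_x$ is orthogonal to $E^{\rm st}_x$, then $(\Pi v,v)=0$, so $v$ is orthogonal to $\mathbf{SD}_{\rm ell}(\tilde G)$. Therefore $\mathrm{pr}_x\mathbf{SD}_{\rm ell}(\tilde G)\subset E^{\rm st}_x$. As $E_x^{\rm st}\subset\mathrm{pr}_I\mathbf{SD}_{\rm ell}(\tilde G)$, the proposition follows. ∎

### 3.6. Proof of Theorem 2 in characteristic zero

Let $f\in\tilde{\mathcal H}$, and let $f'_0$ be any smooth transfer of $f$.

*Existence of a transfer in $\tilde{\mathcal H}'$.* For a Levi subgroup $M'$ of $G'$, define a linear form $\ell$ on $\mathrm{pr}_I\mathbf{SD}_{\rm ell}(\tilde M')$ by
$$\ell(\mathrm{pr}_I\Theta)=i_{M'}(\Theta)(f'_0)=\mathbf T\,i_{M'}(\Theta)(f).$$
It is well defined by 3.4 and 3.1(1).

By 3.5, its domain is a direct sum of subspaces of the finite-dimensional spaces $E_x$ of $\tilde M'$. So there is an orthogonal projection $Q$ of $\mathbf D_{\rm ell}(\tilde M')$ onto this domain. The group $W(M')$ and the unitary unramified twists act by isometries preserving the domain, so they commute with $Q$.

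Put $\ell_{M'}=\ell\circ Q$. This form is $W(M')$-invariant. It is supported on the Iwahori-spherical families, which are finite in number. It is regular along them, because $i_{M'}(\Theta\otimes\chi)(f_0')$ is regular in the unramified character $\chi$. By (b), the forms $\ell_{M'}$ come from a function $f'$.

For stable $\Theta$ we have $Q\Theta=\mathrm{pr}_I\Theta$, hence $i_{M'}(\Theta)(f')=i_{M'}(\Theta)(f'_0)$. By (a), $f'$ is a transfer of $f$.

The traces of $f'$ vanish outside the Iwahori block, so we may replace $f'$ by its component in that block. Let $e_{I'}$ be the idempotent attached to $I'$. This component is a sum of terms $\varphi*e_{I'}*\tilde\varphi$, with $\varphi$ on $G'(F)$ and $\tilde\varphi$ on $\tilde G'(F)$. Each term has the same traces as $e_{I'}*\tilde\varphi*\varphi*e_{I'}$. We may thus take $f'\in\tilde{\mathcal H}'$.

*Compatibility with the centre.* Let $f'\in\tilde{\mathcal H}'$ be any transfer of $f$. Let $\Theta'=i_{M'}(\Theta)$ with $\Theta\in\mathbf{SD}_{\rm ell}(\tilde M')$. By 3.5, for each $x\in\mathcal X$ there is a stable $\Theta'_x$ with $\mathrm{pr}_I\Theta'_x=\mathrm{pr}_x\Theta'$.

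Apply 3.4 to $\Theta'-\Theta'_x$ at $x$, and to $\Theta'_x$ at every other point. This gives $\mathrm{pr}_I\mathbf T\Theta'_x=\mathrm{pr}_x\mathbf T\Theta'$. By 3.1(1),
$$\mathbf T\Theta'(z*f)=\sum_xz(x)\,\mathbf T\Theta'_x(f)=\sum_xz(x)\,\Theta'_x(f')=\Theta'(b(z)*f').$$
These $\Theta'$ span $\mathbf{SD}(\tilde G')$. By (a), $b(z)*f'$ is a transfer of $z*f$. ∎

## 4. The case where $F$ has positive characteristic

### 4.1. Close fields

Let $F=k((\varpi))$, and let $F_n=\mathbb W[1/p](\varpi_n)$ with $\varpi_n^n=p$. Let $\mathfrak o_n$ be the ring of integers of $F_n$. By the lemma of 2.2 our data are defined over $\mathbb W$, hence over every $F_n$. An index $n$ refers to $F_n$.

Fix a non-principal ultrafilter on the positive integers. The phrase "almost all $n$" refers to it. Let $F^*$ and $\mathfrak O$ be the ultraproducts of the $F_n$ and of the $\mathfrak o_n$, and put $\boldsymbol\varpi=(\varpi_n)$.

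For $n\geq m$ we have $\mathfrak o_n/\varpi_n^m=\mathfrak o/\varpi^m$. This gives a homomorphism $\mathfrak O\to\mathfrak o$ with kernel $\mathfrak m=\bigcap_m\boldsymbol\varpi^m\mathfrak O$. It is surjective, as one sees by truncating power series.

Let $R=\mathfrak O[1/\boldsymbol\varpi]$ be the ring of bounded sequences. It is a valuation ring of $F^*$, with maximal ideal $\mathfrak m$ and residue field $F$. It is henselian, being a coarsening of the henselian valuation ring $\mathfrak O$.

We write $\mathbf x$ for a point over $R$, $x_n$ for its components, and $x$ for its reduction. By Hensel's lemma, every $F$-point of a smooth $R$-scheme lifts to an $R$-point.

A finite separable extension $L/F$ lifts uniquely to a finite étale local $R$-algebra $R_L$. Its fraction field is the ultraproduct of extensions $L_n/F_n$. Being the integral closure of $R$, the ring $R_L$ consists of the bounded sequences. The ultraproduct of the rings of integers of the $L_n$ reduces to a valuation ring of $L$ above $\mathfrak o$, that is, to $\mathfrak o_L$.

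Hence, for almost all $n$, the fields $L_n$ and $L$ have the same residue field and ramification index. For $\mathbf x\in R_L^\times$, the elements $x_n$ and $x$ have the same valuation for almost all $n$.

If $L/F$ is Galois, then so is $L_n/F_n$ for almost all $n$, with the same group and the same action on the residue field. The group $W_F/I_L$ consists of the pairs $(\sigma,j)\in\mathrm{Gal}(L/F)\times\mathbb Z$ such that $\sigma$ acts on the residue field as $\phi^j$. So, for almost all $n$,
$$W_F/I_L=W_{F_n}/I_{L_n}.\tag{1}$$
A continuous character or cocycle of a Weil group factors through such a quotient. It therefore has a counterpart over $F_n$ for almost all $n$.

### 4.2. Class field theory

**Lemma 1.** *Let $E/F$ be finite and separable, and let $\chi$ be a character of $W_E$, viewed also as a character of $E^\times$. For $\mathbf x\in R_E^\times$, we have $\chi_n(x_n)=\chi(x)$ for almost all $n$.*

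*Proof.* The group $R_E^\times$ is generated by lifts of uniformizers, so we may assume that $x$ is a uniformizer. Suppose $\chi$ is trivial on $1+\mathfrak p_E^m$. Let $E'/E$ be the totally ramified abelian extension with norm group $x^{\mathbb Z}(1+\mathfrak p_E^m)$. Then $\chi$ factors through the Weil group $\mathrm{Gal}(E'/E)\times\mathbb Z$ of $E'E^{\rm nr}/E$, in which the symbol of $x$ is $(1,1)$.

The norm map is smooth, so $\mathbf x$ is a norm from $R_{E'}$. Thus, for almost all $n$, $x_n$ is a uniformizer of $E_n$ and a norm from $E'_n$. Its symbol is again $(1,1)$. ∎

**Lemma 2.** *Let $S$ be a torus over $R$, and $t:W_F\to\hat S$ a continuous cocycle. For $\mathbf x\in S(R)$, we have $\langle x_n,t_n\rangle=\langle x,t\rangle$ for almost all $n$.*

*Proof.* Embed $S$ in a product $J$ of tori $\mathrm{Res}_{R_L/R}\mathbb G_m$. Characters of $S(F)$ extend to $J(F)$, so $t$ is cohomologous to the image of a cocycle with values in $\hat J$. The same relation holds over $F_n$, by 4.1(1). By functoriality we may assume $S=J$, and Shapiro's lemma reduces us to Lemma 1. ∎

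### 4.3. Comparison of the transfer factors

The kernel of $G(R)\to G(F)$ lies in every congruence subgroup of $G(\mathfrak O)$, and $G(\mathfrak O)\to K$ is surjective. It follows that, for $\mathbf g\in G(R)$:

(1) for almost all $n$, the elements $g_n$ and $g$ lie in Iwahori double cosets with the same index in the extended affine Weyl group.

**Proposition.** *Let $(\boldsymbol\delta,\boldsymbol\gamma)\in\mathcal D(R)$. For any choices made in 2.4, we have $\Delta_n(\delta_n,\gamma_n)=\Delta(\delta,\gamma)$ for almost all $n$.*

*Proof.* Take $L$ as in 2.4. The scheme of diagrams is smooth over $\mathcal D$. So the chosen diagram lifts to a diagram $(\mathbf g',\mathbf g,\boldsymbol\nu)$ for $(\boldsymbol\delta,\boldsymbol\gamma)$ over $R_L$.

Two $R_L$-points of the torsor $Y$ above $\boldsymbol\gamma$ differ by an element of $W^\theta$. Hence $\mathbf g\sigma(\mathbf g)^{-1}$ normalizes $T$, and its class is $w_\sigma$, as one sees by reduction. The same argument applies to $w'_\sigma$. The components of the lift are therefore diagrams over the $L_n$ with the same $w_\sigma$ and $w'_\sigma$. The tori $S$, $J$ and $S_1$ are defined over $R$.

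Lift the $a$-data to $R_L^\times$. This can be done one orbit at a time. For a symmetric orbit one must lift an element of trace zero in an étale quadratic algebra, which is possible because the trace is surjective.

Transport the $\chi$-data by 4.1(1). The conditions that define $\chi$-data involve only conjugation and the transfer map between subgroups of the Weil group, so they are preserved. With the same coset representatives in the definition of $\hat r$ and $\hat r'$, the cocycles $t_n$ and $t_{1,n}$ are the counterparts of $t$ and $t_1$.

We now compare the three factors of 2.4(1).

- The elements $d_\alpha$ formed over $R_L$ are units, because $D$ is invertible. Each is defined over the field of definition of its restricted root. Lemma 1 of 4.2 gives the equality of the factors $\Delta_{II}$.
- The factors $\tilde\lambda$ agree by (1).
- The cocycle $\mathbf V$ takes values in $S_{\rm sc}(R_L)$, and $J(R_L)$ is an induced module. So $\mathbf V$ is the coboundary of some $\mathbf j\in J(R_L)$. After multiplying $\mathbf j$ by an element of $J(R)$, we may assume that it lifts $j$. Then $(\mathbf j^{-1},\boldsymbol\nu_{\rm ad})\in S_1(R)$ lifts $\nu_1$. Lemma 2 of 4.2 and formula 2.4(2) give the equality of the pairings. ∎

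The factor $\Delta_n$ does not depend on any choice [MW, I.6.3], and every point of $\mathcal D(F)$ lifts to $R$. Hence $\Delta$ does not depend on any choice. Lifting $g$ proves 2.4(3). A stable conjugate of $\delta$ lifts to a point with the same image as $\boldsymbol\delta$ in $\tilde T'_{\rm reg}/W'$, by smoothness. This proves that $\Delta$ depends only on the stable class of $\delta$.

### 4.4. Comparison of the integrals

Let $X$ be a smooth, locally closed subscheme of an affine space over $\mathbb W$. Let $u_n$ and $u$ be complex functions on $X(F_n)$ and $X(F)$. We write $u_n\to u$ if, for every $\mathbf x\in X(R)$, we have $u_n(x_n)=u(x)$ for almost all $n$.

**Lemma 1.** *Suppose $u_n\to u$.*

*(i) The function $u$ is locally constant.*

*(ii) If $X$ is $\tilde G$ or $\tilde G'$, and the supports of the $u_n$ are uniformly bounded, then $\int u_n=\int u$ for almost all $n$.*

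*Proof.* Fix $\mathbf x\in X(R)$. Let $B_n(m)$ be the set of points of $X(F_n)$ whose coordinates are congruent to those of $x_n$ modulo $\varpi_n^m$. We claim that for some $m$, the function $u_n$ is equal to $u(x)$ on $B_n(m)$ for almost all $n$.

Suppose not. For almost all $n$, let $m(n)$ be the largest $m\leq n$ for which $B_n(m)$ contains a point $y_n$ with $u_n(y_n)\neq u(x)$. Then $m(n)$ tends to infinity along the ultrafilter. So $(y_n)$ is a point of $X(R)$ that lifts $x$. This contradicts $u_n\to u$, and proves the claim. Lifting the points of $X(F)$ congruent to $x$ modulo $\varpi^m$ now gives (i).

For (ii), let $K(m)$ and $K_n(m)$ be the principal congruence subgroups. They have the same volume for $m\ge1$. By the claim, the compact set of points of $\tilde G(F)$ satisfying the given bound is covered by finitely many disjoint cosets $K(m_i)\gamma_i$ with the following property: $u$ is constant on $K(m_i)\gamma_i$ and, for almost all $n$, $u_n$ takes the same constant value on $K_n(m_i)\gamma_{i,n}$.

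For almost all $n$, the latter cosets are disjoint and cover the support of $u_n$. Indeed, a sequence of counterexamples would be bounded, and would reduce to a counterexample over $F$. The two integrals are thus the same finite sum. ∎

By (i) and 4.3, $\Delta$ is locally constant. This completes the verification of the properties stated in 2.4.

Fix $\delta\in\tilde G'_{\rm reg}(F)$ and a lift $\boldsymbol\delta$. The centralizer $S'$ of $\boldsymbol\delta$ is a torus over $R$. For $m$ so large that $K'(m)\delta\subset\tilde G'_{\rm reg}(F)$, put
$$\Omega=(S'(F)\cap K'(m))\,\delta,\qquad\Omega_n=(S'(F_n)\cap K'_n(m))\,\delta_n.$$
The sequences of points of the $\Omega_n$ are exactly the $R$-points of $S'\boldsymbol\delta$ that reduce into $\Omega$. In particular, $\Omega_n$ consists of regular elements for almost all $n$.

**Lemma 2.** *We have $\Theta_{\Omega_n}\to\Theta_\Omega$ and $\Theta'_{\Omega_n}\to\Theta'_\Omega$.*

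*Proof.* Let $\boldsymbol\gamma\in\tilde G(R)$. Suppose first that $\Theta_{\Omega_n}(\gamma_n)\neq0$ for almost all $n$. Then $c(\gamma_n)=c(\delta_{1,n})$ for some $\delta_{1,n}\in\Omega_n$. The point $(\boldsymbol\gamma,c(\boldsymbol\delta_1))$ of $(\tilde G\times\mathfrak c)(R)$ lies generically on the graph of $c$. This graph is closed, so $\gamma$ is regular. Thus both sides vanish when $\gamma$ is not regular.

Suppose now that $\gamma$ is regular. The regular part of $S'\boldsymbol\delta$ is finite étale over $\mathfrak c$. Its fibre above $c(\boldsymbol\gamma)$ is therefore finite étale over $R$. As $R$ is normal and henselian, the points of this fibre over $F^*$, over $R$ and over $F$ are in bijection.

So, for almost all $n$, the sums that define $\Theta_{\Omega_n}(\gamma_n)$ and $\Theta_\Omega(\gamma)$ have the same index set. Their terms agree by 4.3, and $|D(\gamma_n)|=|D(\gamma)|$ by 4.1. The proof for $\Theta'$ is the same, with $\tilde T'_{\rm reg}/W'$ in place of $\mathfrak c$. ∎

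The Iwahori–Matsumoto and Bernstein presentations depend only on the root datum, on $\phi$ and on $q$. Matching double cosets therefore identifies $\mathcal H$, $\mathcal Z$, $\mathcal H_K$, $\tilde{\mathcal H}$, their primed versions, and $b$, with their counterparts over $F_n$. Write $f\mapsto f_n$ for these identifications. By 4.3(1), we have $f_n\to f$. The two lemmas give the following.

**Proposition.** *For $f\in\tilde{\mathcal H}$ and $f'\in\tilde{\mathcal H}'$, and for almost all $n$,*
$$\int f_n\,\Theta_{\Omega_n}=\int f\,\Theta_\Omega,\qquad\int f'_n\,\Theta'_{\Omega_n}=\int f'\,\Theta'_\Omega.$$

### 4.5. Proof of Theorem 1

Let $f\in\mathcal H_K$. By [LMW] and [LW], the functions $f_n*\mathbf 1_{\tilde K_n}$ and $b(f_n)*\mathbf 1_{\tilde K'_n}$ satisfy 2.5(2) for $\Omega_n$. By the proposition of 4.4, the functions $f*\mathbf 1_{\tilde K}$ and $b(f)*\mathbf 1_{\tilde K'}$ satisfy 2.5(2) for $\Omega$. These sets $\Omega$ form a basis of neighbourhoods of $\delta$ in $S'(F)\delta$, and $\delta$ is arbitrary. ∎

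### 4.6. Proof of Theorem 2

We need to bound the support of the transfers uniformly in $n$.

**Lemma.** *For $f\in\tilde{\mathcal H}$, there is a finite-dimensional subspace $\mathcal V\subset\tilde{\mathcal H}'$ which contains a transfer of $f_n$ for every $n$.*

*Proof.* Define the Newton point of a regular element over $F_n$ to be the valuation of $\xi(\nu)$ in $X_*(T')_{\mathbb Q}$, normalized by $\varpi_n$. It is well defined modulo $W^\theta$ on $\tilde G$, and modulo $W'$ on $\tilde G'$.

Let $N$ be the order of $\theta$. If $\gamma=g_1e$ is conjugate to $\nu e$, then $g_1\theta(g_1)\cdots\theta^{N-1}(g_1)$ is conjugate to $\nu\theta(\nu)\cdots\theta^{N-1}(\nu)$. Consider the eigenvalues of this element in a faithful representation. They show that the Newton points of the regular elements in the support of $f_n$ lie in a bounded $W^\theta$-stable set $C$ independent of $n$.

We use a theorem of He and Nie ([HN, Theorem A and Proposition 2.7], recalled in [He, §2]). Let $w$ be an element of the extended affine Weyl group of $G'$. By successive conjugations by simple reflections that do not increase the length, $w$ can be brought to a form $uy$ where:

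- $y$ is straight, that is, $\ell(y^j)=j\ell(y)$ for all $j\geq1$;
- $u$ lies in a finite standard parabolic subgroup $W_J$;
- $y$ is minimal in $W_Jy$ and normalizes $J$.

By induction on the length and the quadratic relations, the functions $\mathbf 1_{I'uyI'}$ span $\mathcal H'$ modulo commutators. The element $\delta'_0$ normalizes every double coset of $I'$. So, up to functions with zero orbital integrals, $\tilde{\mathcal H}'$ is spanned by the functions $\mathbf 1_{I'uyI'\delta'_0}$.

Let $\mathcal P_J$ be the parahoric subgroup attached to $J$. The conditions on $y$ give $(I'uyI')^j\subset\mathcal P_Jy^jI'$. For $j$ sufficiently divisible, $y^j$ is the translation by $j\nu_y$, where $\nu_y$ is a rational cocharacter. Apply the spectral radius formula in every algebraic representation of $G'$. It shows that every regular element of $I'uyI'\delta'_0$ has Newton point $\nu_y$.

Only finitely many pairs $(u,y)$ have $\nu_y\in C$. Indeed, $\nu_y$ determines both the length of $y$ and its image in $X_*(G'/G'_{\rm der})$. Let $\mathcal V$ be the span of the corresponding functions.

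By 3.6, $f_n$ has a transfer in $\tilde{\mathcal H}'$, which we may take to be a combination of the $\mathbf 1_{I'uyI'\delta'_0}$. Its stable orbital integrals vanish at Newton points outside $C$. Discard the terms with $\nu_y\notin C$. The stable orbital integrals at Newton points in $C$ are unchanged, and the others are still zero. The result is a transfer of $f_n$ that lies in $\mathcal V$. ∎

For $z\in\mathcal Z$ and $\Omega$ as in 4.4, consider the equation
$$\int(b(z)*f')\,\Theta'_\Omega=\int(z*f)\,\Theta_\Omega\tag{1}$$
in the unknown $f'\in\mathcal V$. Take finitely many of these equations. Apply the proposition of 4.4 to the functions $z*f$, and to the functions $b(z)*f'$ with $f'$ in a basis of $\mathcal V$. For almost all $n$, the equations then have exactly the same coefficients as their counterparts over $F_n$.

Those counterparts have a common solution, by the lemma and by the last assertion of Theorem 2 in characteristic zero. So every finite subsystem of (1) has a solution. Since $\mathcal V$ has finite dimension, the whole system has a solution $f'$. By 2.5(2), $b(z)*f'$ is a transfer of $z*f$ for every $z\in\mathcal Z$. ∎
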